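\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=3.5cm]{geometry}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\bb}{\mathbb{B}}
\newcommand{\ptl}{\partial}
\DeclareMathOperator{\divv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The isoperimetric problem in $H^m\times\rr^n$ and $H^m\times H^n$]
{A solution by calibration of the isoperimetric problem in $H^m\times\rr^n$ and $H^m\times H^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{49Q20, 53C42, 53C35}
\keywords{Isoperimetric problem, hyperbolic space, symmetric space, constant mean curvature, calibration}

\begin{abstract}
Let $M$ be the product of a real hyperbolic space with a Euclidean space or with another real hyperbolic space, the dimensions and curvatures being arbitrary. We prove that $M$ has exactly one isoperimetric region of each volume, up to isometries, and that the boundaries of these regions are precisely the compact connected embedded hypersurfaces with constant mean curvature. By a recent result of Kalaj, the classification of isoperimetric regions extends to factors which are arbitrary rank one symmetric spaces of non-compact type.
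\end{abstract}

\maketitle

\section{Introduction}

In 1989 W.-T.~Hsiang and W.-Y.~Hsiang \cite{hh} began to study two uniqueness questions in symmetric spaces of non-compact type, see also \cite{hs}. Is an isoperimetric region determined, up to isometries, by its volume? And is a compact embedded hypersurface with constant mean curvature determined by the value of that constant? For the real hyperbolic space $H^m$ both answers are classical. The simplest spaces of higher rank are the products $H^m\times\rr^n$ and $H^m\times H^n$.

It is shown in \cite{hh} that, in products of hyperbolic and Euclidean spaces, both kinds of objects are invariant under the isotropy group of a point. With two factors they are therefore generated by solutions of an ordinary differential equation. In $H^m\times\rr$ this equation has a first integral, and the isoperimetric problem was solved in that case in \cite{hh}; the proof of uniqueness was completed by R.~F.~de Lima, M.~F.~Elbert and B.~Nelli \cite{len}. When both factors have dimension at least two, no first integral is available. As far as we know, it has remained open, even in $H^2\times\rr^2$ and $H^2\times H^2$, whether the volume determines the isoperimetric region, and whether every invariant sphere with constant mean curvature bounds one. Symmetry alone does not decide this: R.~Pedrosa \cite{ped} showed that some rotational spheres with constant mean curvature in $S^2\times\rr$ are not isoperimetric. Among recent results in other homogeneous spaces, J.~M.~Espinar and P.~Mira \cite{em} have solved the isoperimetric problem in $\mathrm{Nil}_3$, and D.~Kalaj \cite{ka} has proved the Gromov--Ros conjecture, according to which the isoperimetric regions of a rank one symmetric space of non-compact type are its geodesic balls.

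In this paper we answer both questions for $H^m\times\rr^n$ and $H^m\times H^n$. We prove in Theorem~\ref{th:main} that there is exactly one invariant convex sphere for each mean curvature $H$ above an explicit threshold, that the balls $\bb_H$ enclosed by these spheres take each volume exactly once, and that every set $E$ of finite perimeter and finite volume satisfies
\begin{equation}
\tag{*}
|\ptl E|\ge|\ptl\bb_H|\,\bigg(\frac{|E|}{|\bb_H|}\bigg)^{H|\bb_H|/|\ptl\bb_H|}.
\end{equation}
For $|E|>0$, equality holds only when $E$ is congruent to $\bb_H$. In $\rr^N$ the exponent would be $(N-1)/N$, and (*) would be the classical isoperimetric inequality. Corollary~\ref{cor:alex} then classifies the compact embedded hypersurfaces with constant mean curvature. Theorem~\ref{th:main} also holds with complex, quaternionic or octonionic hyperbolic factors, and only this extension depends on the preprint \cite{ka}. Products of three or more factors are not treated, unless all but one are Euclidean.

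The use of a calibration is suggested by the argument of M.~Ritor\'e \cite{rit} in the Heisenberg group, which in turn goes back to the work of Schwarz and Schmidt on rotationally symmetric sets. There the unit normal of a sphere with constant mean curvature is carried along the vertical lines of a cylinder. The divergence theorem compares the sphere with every set trapped between its equatorial disk and that cylinder, and a convexity argument in one variable accounts for the difference of volumes. Our vector field extends the normal of the sphere along the fibres $\{x\}\times M_2$ of a product $M_1\times M_2$. It needs no trapping condition, since we first reparametrize the base by a monotone radial map, as in the proofs of H.~Knothe \cite{kn} and M.~Gromov \cite{gr} in $\rr^N$. Their arithmetic-geometric mean inequality is not sharp here, since the spheres are not umbilic. We use instead convexity in the logarithm of the radius, a change of variable familiar from the study of unconditional convex bodies \cite{cfm}. One error term is left, and it has the right sign because of a lower bound for the curvature of the meridians, Lemma~\ref{lem:chi}. The spheres are never computed.

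Two sections follow. Section~\ref{sec:prel} contains the known results we rely on and the properties of invariant hypersurfaces. Theorem~\ref{th:main} and its corollary are stated and proved in Section~\ref{sec:isop}.

\section{Preliminaries}
\label{sec:prel}

\subsection{The factors}

Throughout the paper $M=M_1\times M_2$, where $M_1$ is a rank one symmetric space of non-compact type of dimension $m\ge2$, and $M_2$, of dimension $n\ge1$, is either such a space or $\rr^n$. The metric of each factor may be scaled arbitrarily. We fix a point $(o_1,o_2)\in M$ and write $r=d(x,o_1)$, $\rho=d(y,o_2)$ for $(x,y)\in M$. The orbits of the product of the isotropy groups of $o_1$ and $o_2$ are the level sets of $(r,\rho)$. A set is \emph{invariant} if it is a union of orbits.

Let $f(r)$ and $g(\rho)$ be the areas of the geodesic spheres in $M_1$ and $M_2$, with $g\equiv2$ if $n=1$. We put
\[
a=\frac{f'}{f},\qquad b=\frac{g'}{g},\qquad G(\rho)=\int_0^\rho g,\qquad q=\frac gG,\qquad \psi=q-b .
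\]
The function $f$ is a multiple of $\sinh^{m-1}(\alpha r)\cosh^{d-1}(\alpha r)$, where $\alpha>0$ and $d\le m$ is the dimension of the underlying division algebra ($d=1$ for $H^m$). Hence
\begin{equation}
\label{eq:a}
a=\alpha(m-1)\coth(\alpha r)+\alpha(d-1)\tanh(\alpha r)
=\alpha(m-d)\coth(\alpha r)+2\alpha(d-1)\coth(2\alpha r).
\end{equation}
Let $h_1$, $h_2$ be the limits of $a$, $b$ at infinity, and set
\[
H_0:=\sqrt{h_1^2+h_2^2}.
\]
For $H^m\times H^n$ with both curvatures equal to $-1$ we have $h_1=m-1$ and $h_2=n-1$.

\begin{lemma}
\label{lem:factors}
\begin{enumerate}
\item[(i)] The function $(1/a)'$ is positive and strictly decreasing.
\item[(ii)] As functions of $\log r$, $\log a$ is convex and $\log f$ is strictly convex.
\item[(iii)] $b$ is non-negative and non-increasing, $\psi>0$, and $\psi/q$ is non-increasing. Moreover, $\log q$ is a convex function of $\log G$, with derivative $-\psi/q$.
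\end{enumerate}
\end{lemma}

\begin{proof}
With $T=\tanh(\alpha r)$ we have $\alpha/a=T/(m-1+(d-1)T^2)$. The derivative of this expression in $T$ is positive and non-increasing on $[0,1)$, while $dT/dr$ is positive and strictly decreasing. This proves (i).

Since $1/a$ is strictly concave and vanishes at $0$, the function $ra=d\log f/d\log r$ is strictly increasing. The derivative of $\log\coth r$ with respect to $\log r$ is $-2r/\sinh(2r)$, which is increasing. A sum of log-convex functions is log-convex, so (ii) follows from \eqref{eq:a}.

From $q'=-q\psi$ and $(\log G)'=q$ we get $d\log q/d\log G=-\psi/q$. If $M_2=\rr^n$, then $\psi=1/\rho$ and $\psi/q=1/n$. Otherwise (i) applies to $b$, and an integration by parts gives
\[
G=\int_0^\rho\frac{g'}{b}=\frac gb-\int_0^\rho g\,(1/b)'\le\frac gb-G\,(1/b)'(\rho).
\]
So $R:=bG/g=1-\psi/q$ satisfies $R\,(1+(1/b)')\le1$. Therefore $R<1$ and $R'=b\,\big(1-R-R\,(1/b)'\big)\ge0$, which proves (iii).
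\end{proof}

\subsection{Volume and perimeter}
\label{sub:known}

We denote by $|E|$ the volume of a set and by $|\ptl E|$ its perimeter. Sets that differ by a null set are identified. The isoperimetric profile of $M$ is $I(V):=\inf\{|\ptl E|:|E|=V\}$, and a set attaining this infimum is an \emph{isoperimetric region}. We use the following known results.

\begin{enumerate}
\item[(A)] In each factor, geodesic balls have least perimeter among sets of the same volume, and they are the only minimizers. This is classical for $\rr^n$ and $H^n$, see \cite{sch}, \cite{book}. For the other rank one spaces it is the theorem of Kalaj \cite{ka}.
\item[(B)] Since $M$ is homogeneous, it has isoperimetric regions of every volume $V>0$, and they are bounded \cite{book}. The boundary of such a region is the union of a real analytic hypersurface with constant mean curvature and a closed singular set of Hausdorff dimension at most $m+n-8$, see \cite{gmt}, \cite{mo}.
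\item[(C)] For $E\subset M$ let $E_x:=\{y:(x,y)\in E\}$. The Schwarz symmetrization $\sigma_2E$ is obtained by replacing each $E_x$ by the ball of the same volume centered at $o_2$. Because of (A), $|\sigma_2E|=|E|$ and $|\ptl(\sigma_2E)|\le|\ptl E|$, see \cite{ros}, \cite{mhh}. The same holds for the symmetrization $\sigma_1$ in the first factor.
\end{enumerate}

We call an invariant set \emph{monotone} if its slices in both factors are empty or balls centered at $o_1$, $o_2$. For bounded $E$, the set $\sigma_1\sigma_2E$ is bounded and monotone. Indeed, the slices of $\sigma_2E$ in the first factor shrink as $\rho$ grows, and $\sigma_1$ preserves this property.

\subsection{Invariant hypersurfaces}

The mean curvature is the sum of the principal curvatures, with the sign that makes it positive on small spheres. An invariant hypersurface is generated by a curve in the quadrant $r,\rho\ge0$. If $(c,s)$ is the outer unit normal of the curve and $\kappa$ its curvature, the mean curvature of the hypersurface is $\kappa+a(r)\,c+b(\rho)\,s$.

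Consider the graph $\rho=\beta(r)$ of a bounded smooth function $\beta:(0,r_0)\to(0,\infty)$ with $\beta'<0$ and $\beta(r)\to0$ as $r\to r_0$. We regard $c$, $s$, $\kappa$ as functions of $r$, and we evaluate $g$, $b$, $q$, $\psi$ at $\beta(r)$ unless another argument is shown. Then $c,s>0$ and
\[
\beta'=-c/s,\qquad c'=\kappa,\qquad s'=-c\kappa/s .
\]
The graph is a \emph{profile curve} with mean curvature $H\in\rr$ if
\begin{equation}
\label{eq:cmc}
\kappa+ac+bs=H
\end{equation}
and $gs\to0$ as $r\to r_0$. The last condition is automatic when $n\ge2$. The \emph{ball} of the profile curve is the invariant set $\bb=\{r<r_0,\ \rho<\beta(r)\}$. Its slices $\bb_x$ have volume $v(r):=G(\beta(r))$, and
\[
v'=-\frac{gc}{s},\qquad |\bb|=\int_0^{r_0}fv\,dr,\qquad |\ptl\bb|=\int_0^{r_0}\frac{fg}{s}\,dr .
\]
Equation \eqref{eq:cmc} can be written in the two forms
\begin{equation}
\label{eq:flux}
(fc)'=f\,(H-bs),\qquad (gs)'=v'\,(H-ac).
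\end{equation}

\begin{lemma}
\label{lem:bounded}
On a profile curve, $ac$, $sq$, $s\psi$ and $\kappa$ are bounded, $c=O(r)$ and $s=O(\beta)$. The boundary $\ptl\bb$ is a real analytic sphere with constant mean curvature $H$.
\end{lemma}

\begin{proof}
Near $r=0$ the function $bs$ is bounded, and $f(0)=0$. Integrating the first equation in \eqref{eq:flux} we get $c=O(r)$, so that $ac$ is bounded. Integrating the second one from $r_0$, we see that $sq=gs/v$ is an average of $H-ac$. Hence $sq$ is bounded and $s=O(\beta)$. As $0\le b<q$, the functions $bs$, $s\psi$ and $\kappa$ are bounded too.

It follows that $\ptl\bb$ is of class $C^{1,1}$, also along $r=0$ and $\rho=0$. It has mean curvature $H$ almost everywhere, so it is analytic by elliptic regularity. Since $rc+\beta s>0$, it is a radial graph about $(o_1,o_2)$.
\end{proof}

\begin{lemma}
\label{lem:profile}
Let $E$ be a bounded monotone set of positive volume. Assume that $\ptl E$ is smooth and has constant mean curvature $H$ near its points with $r,\rho>0$ and, if $n=1$, also near those with $\rho=0$. Then $E$ is the ball of a profile curve. In particular, for every $V>0$ some profile curve has a ball which is an isoperimetric region of volume $V$.
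\end{lemma}

\begin{proof}
In the open quadrant, $\ptl E$ is generated by a smooth monotone curve joining the two axes. Write its normal as $(\cos\theta,\sin\theta)$, with $0\le\theta\le\pi/2$. In terms of arc length,
\[
\dot r=-\sin\theta,\qquad\dot\rho=\cos\theta,\qquad\dot\theta=H-a\cos\theta-b\sin\theta .
\]
If $\theta=0$ at some point, then $\dot\theta=0$ and $H=a(r)$ there. By uniqueness for this system the curve is a half-line on which $r$ is constant, which is impossible since $E$ is bounded. The value $\theta=\pi/2$ is excluded in the same way. So the curve is a graph $\rho=\beta(r)$ with $\beta'<0$. If $n=1$, smoothness and the symmetry $y\mapsto-y$ force $s\to0$ as $r\to r_0$. This proves the first statement.

By (B) and (C) there is a bounded monotone isoperimetric region of volume $V$. Its singular set is invariant. It cannot contain an orbit with $r,\rho>0$, nor one with $r>0$, $\rho=0$ when $n=1$, because these orbits have dimension $m+n-2$. So the first statement applies.
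\end{proof}

\subsection{The curvature of the meridians}

Along a profile curve we define
\[
\chi:=\kappa-s\psi=H-ac-sq,\qquad U:=fv\chi .
\]
By Lemma~\ref{lem:bounded}, $\chi$ is bounded and $U$ tends to $0$ at both ends of $(0,r_0)$. Since $v\chi=v\,(H-ac)-gs$, the second equation in \eqref{eq:flux} gives $(v\chi)'=-v\,(ac)'$ and
\begin{equation}
\label{eq:sq}
(sq)'=\Big(\frac{gs}{v}\Big)'=\frac{v'}{v}\,\chi .
\end{equation}
Therefore
\begin{equation}
\label{eq:U}
U'=fv\,\big(a\chi-a'c-a\kappa\big)=-fv\,\big(a'c+a\,s\psi\big).
\end{equation}

\begin{lemma}
\label{lem:chi}
On every profile curve $\chi\ge0$. In particular $\kappa>0$.
\end{lemma}

\begin{proof}
Let
\[
k_1:=-\frac{a'c}{a}=(1/a)'\cdot ac,\qquad k_2:=s\psi=\frac{\psi}{q}\cdot sq .
\]
Then $U'=fva\,(k_1-k_2)$, $(ac)'=a\,(\kappa-k_1)$ and $\chi=\kappa-k_2$.

Suppose that the set $\{U<0\}$ has a component $J$. As $U$ tends to $0$ at both ends of $J$, there are points $r_1<r_3$ in $J$ with $U'(r_1)<0<U'(r_3)$. Let $r_2$ be the last zero of $k_1-k_2$ in $(r_1,r_3)$. On $(r_2,r_3]$ we have
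\[
k_1>k_2>\kappa .
\]
On this interval $ac$ is decreasing, and so is $k_1$ by Lemma~\ref{lem:factors}(i). On the other hand, $sq$ is increasing by \eqref{eq:sq}, because $v'<0$ and $\chi<0$. The quotient $\psi/q$ is non-decreasing in $r$ by Lemma~\ref{lem:factors}(iii), because $\beta$ decreases. Thus $k_2$ is increasing, and $k_1-k_2$ decreases on $[r_2,r_3]$ from the value $0$. This contradicts $k_1(r_3)>k_2(r_3)$.
\end{proof}

\section{Proof of the isoperimetric inequality}
\label{sec:isop}

\begin{theorem}
\label{th:main}
Let $M=M_1\times M_2$ be as in Section~\ref{sec:prel}. A profile curve with mean curvature $H$ exists if and only if $H>H_0$, and it is unique. Denote its ball by $\bb_H$. The function $H\mapsto|\bb_H|$ is a decreasing homeomorphism from $(H_0,\infty)$ onto $(0,\infty)$. For every $H>H_0$ and every finite perimeter set $E\subset M$ with $0<|E|<\infty$,
\begin{equation}
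\label{eq:main}
|\ptl E|\ge|\ptl\bb_H|\,\bigg(\frac{|E|}{|\bb_H|}\bigg)^{H|\bb_H|/|\ptl\bb_H|},
\end{equation}
with equality if and only if $E$ is congruent to $\bb_H$. In particular, $\bb_H$ is the only isoperimetric region of its volume, up to isometries.
\end{theorem}

\begin{proof}
\emph{Step 1. The calibration.} Take two profile curves. We keep the notation of Section~\ref{sec:prel} for the first one, write $V=|\bb|$ and $P=|\ptl\bb|$, and mark with a tilde the objects attached to the second one. We shall prove that
\begin{equation}
\label{eq:two}
\tilde P\ge P\,(\tilde V/V)^{HV/P},
\end{equation}
with equality only if the two curves coincide.

Let $d\mu:=V^{-1}fv\,dr$, a probability measure on $(0,r_0)$. Let $t:(0,r_0)\to(0,\tilde r_0)$ be the increasing diffeomorphism that takes $\mu$ to $\tilde\mu$, so that
\begin{equation}
\label{eq:transport}
\frac{f(t)\,\tilde v(t)\,t'}{\tilde V}=\frac{f(r)\,v(r)}{V}.
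\end{equation}
We set
\[
\lambda:=\log(\tilde V/V),\qquad z:=\log(t/r),\qquad p:=rt'/t=1+rz' .
\]
The function $z$ is bounded. Indeed, $v$ and $\tilde v$ have finite positive limits at $0$, and $f$ is asymptotic to a multiple of $r^{m-1}$, so $t/r$ has a finite positive limit at $0$.

Put $\hat c:=c\circ t^{-1}$ and $\hat s:=s\circ t^{-1}$, and consider on $\tilde\bb$ the vector field
\[
X:=\hat c(r)\,\nabla r+\hat s(r)\,\frac{q(\tilde\beta(r))}{q(\rho)}\,\nabla\rho .
\]
It has length one on $\ptl\tilde\bb$, and its divergence $\hat c'+a\hat c+\hat s\,q(\tilde\beta)$ is constant on each fibre. We bound $\tilde P$ from below by the flux of $X$. Explicitly, since $\hat c\tilde c+\hat s\tilde s\le1$ and $f\hat c\tilde v$ vanishes at both endpoints,
\begin{align*}
\tilde P&\ge\int_0^{\tilde r_0}\frac{f\,g(\tilde\beta)}{\tilde s}\,(\hat c\tilde c+\hat s\tilde s)\,dr
=\int_0^{\tilde r_0}\big(-f\hat c\,\tilde v'+f\hat s\,q(\tilde\beta)\,\tilde v\big)\,dr\\
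&=\int_0^{\tilde r_0}\big(\hat c'+a\hat c+\hat s\,q(\tilde\beta)\big)\,f\tilde v\,dr .
\end{align*}
Changing variables by means of \eqref{eq:transport} we obtain
\begin{equation}
\label{eq:cal}
\frac{\tilde P}{\tilde V}\ge\int\big(\kappa\,e^{\Delta_1}+ac\,e^{\Delta_2}+sq\,e^{\Delta_3}\big)\,d\mu,
\end{equation}
where
\[
\Delta_1:=-\log t',\qquad \Delta_2:=\log\frac{a(t)}{a(r)},\qquad
\Delta_3:=\log\frac{q(\tilde\beta(t))}{q(\beta(r))}.
\]
When the two curves are the same, $X$ is the unit normal along the boundary and \eqref{eq:cal} is an equality. Together with \eqref{eq:cmc}, this gives
\begin{equation}
\label{eq:phi}
\phi:=\frac PV=\int(\kappa+ac+sq)\,d\mu,\qquad \phi-H=\int s\psi\,d\mu>0 .
\end{equation}

\emph{Step 2. The convexity estimate.} We have $\Delta_1=-z-\log p$. Lemma~\ref{lem:factors}(ii) gives
\begin{equation}
\label{eq:tangent}
\Delta_2\ge\frac{ra'}{a}\,z,\qquad \log\frac{f(t)}{f(r)}\ge ra\,z,
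\end{equation}
and the second inequality is strict wherever $z\ne0$. By Lemma~\ref{lem:factors}(iii), \eqref{eq:transport} and \eqref{eq:tangent},
\begin{align*}
\Delta_3\ge-\frac\psi q\,\log\frac{\tilde v(t)}{v(r)}
&=\frac\psi q\,\Big(\log\frac{f(t)}{f(r)}+z+\log p-\lambda\Big)\\
&\ge\frac\psi q\,\big(raz+z+\log p-\lambda\big).
\end{align*}
Adding these estimates with the weights $\kappa$, $ac$, $sq$, we get
\[
\Delta:=\kappa\Delta_1+ac\,\Delta_2+sq\,\Delta_3\ge-\chi\,(z+\log p)+rz\,(a'c+a\,s\psi)-\lambda\,s\psi .
\]
Now $z+\log p\le z+p-1=(rz)'$, and $\chi\ge0$ by Lemma~\ref{lem:chi}. Multiplying by $fv$ and using \eqref{eq:U}, we arrive at
\begin{equation}
\label{eq:exact}
fv\,\Delta\ge-(U\,rz)'-\lambda\,fv\,s\psi .
\end{equation}

Let $\delta:=-\lambda\,(\phi-H)/\phi$. The three weights are positive and $e^{\Delta_i}\ge e^\delta(1-\delta+\Delta_i)$. Hence the integrand in \eqref{eq:cal} is at least
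\[
e^\delta\,\big((1-\delta)(\kappa+ac+sq)+\Delta\big).
\]
We insert \eqref{eq:exact}, integrate over compact subintervals of $(0,r_0)$, and pass to the limit. The boundary terms disappear because $U\,rz$ tends to $0$ at both ends. By \eqref{eq:phi},
\[
\frac{\tilde P}{\tilde V}\ge e^\delta\,\big((1-\delta)\,\phi-\lambda\,(\phi-H)\big)=e^\delta\phi .
\]
Since $\lambda+\delta=\lambda H/\phi$, this is \eqref{eq:two}.

If equality holds, the strictness in \eqref{eq:tangent} forces $z\equiv0$, and we must also have $\Delta_1\equiv\delta$. Then $\delta=0$, so $\lambda=0$, and \eqref{eq:transport} gives $\tilde v=v$. The two curves coincide.

\emph{Step 3. The family of spheres.} Given $W>0$, Lemma~\ref{lem:profile} allows us to choose the second curve so that $\tilde V=W$ and $\tilde P=I(W)$. So the ball of any profile curve satisfies
\begin{equation}
\label{eq:lower}
I(W)\ge P\,(W/V)^{HV/P}\qquad\text{for all }W>0 .
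\end{equation}
Taking $W=V$ we see that this ball is an isoperimetric region. By the equality case of \eqref{eq:two}, there is exactly one profile curve for each volume $V>0$. Let $H(V)$ be its mean curvature.

For $\tau>0$ apply the dilation $(r,\rho)\mapsto(\tau r,\tau\rho)$ to this curve. The resulting hypersurfaces foliate $M\setminus\{(o_1,o_2)\}$, and their mean curvature
\[
\kappa/\tau+a(\tau r)\,c+b(\tau\beta)\,s
\]
is strictly decreasing in $\tau$ by Lemmas~\ref{lem:factors} and \ref{lem:chi}. By the first variation formula, the functional $\text{area}-H(V)\,\text{volume}$ has a strict maximum along this family at $\tau=1$. The enclosed volumes take all positive values, and so
\begin{equation}
\label{eq:upper}
I(W)<I(V)+H(V)\,(W-V)\qquad\text{for all }W\ne V .
\end{equation}
Adding \eqref{eq:upper} to the same inequality with $V$ and $W$ exchanged, we find that $H(V)$ is strictly decreasing. Moreover, $I$ is concave by \eqref{eq:upper}, and differentiable with $I'(V)=H(V)$ by \eqref{eq:lower} and \eqref{eq:upper}. Hence $H(V)$ is continuous.

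Let us find its range. Along a profile curve $c$ increases from $0$ to $1$, and $0<\kappa\le H$. Since $dc/dr=ds/d\rho=\kappa$, the curve meets both axes at distance at least $1/H$ from the origin. As $\beta$ is concave, the ball contains $\{r+\rho<1/H\}$. Thus $H(V)\to\infty$ as $V\to0$.

By \eqref{eq:cmc} we have $H(V)>h_1c+h_2s$ for every unit vector $(c,s)$ with positive entries. So $H_\infty:=\lim_{V\to\infty}H(V)\ge H_0$. By \eqref{eq:phi}, $I(V)\ge H_\infty V$ for all $V$. Applied to the geodesic balls $B_R$ of $M$, this gives $\frac{d}{dR}|B_R|\ge H_\infty|B_R|$. But $f(r)\le Ce^{h_1r}$ and $g(\rho)\le C(1+\rho)^{n-1}e^{h_2\rho}$, so that $|B_R|\le C'(1+R)^{n+1}e^{H_0R}$. We conclude that $H_\infty=H_0$.

This proves the assertions about the family $\bb_H$, and \eqref{eq:main} follows from \eqref{eq:lower}.

\emph{Step 4. The case of equality.} We first prove the following claim: if $E$ is an isoperimetric region and $\sigma_2E$ is congruent to a ball $\bb=\bb_H$, then so is $E$.

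After an isometry of $M_1$ we may assume that $|E_x|=v(r)$ for almost every $x$. Here we extend $v$, $c$, $s$ to $r\ge r_0$ by the values $0$, $1$, $0$. By Lemma~\ref{lem:bounded}, the field $\xi:=c(r)\,\nabla r$ is locally Lipschitz on $M_1$. Let $\nu=(\nu_1,\nu_2)$ be the outer unit normal on the reduced boundary $\ptl^*E$. By the divergence theorem, the slicing formula for sets of finite perimeter, and (A),
\begin{align*}
|\ptl E|&\ge\int_{\ptl^*E}\big(\langle\xi,\nu_1\rangle+s\,|\nu_2|\big)
=\int_{M_1}\big(v\divv\xi+s\,|\ptl E_x|\big)\,dx\\
&\ge\int_{\{r<r_0\}}\big(v\divv\xi+sg\big)\,dx=|\ptl\bb| .
\end{align*}
The last identity is the same computation for $\bb$ in place of $E$. As $|\ptl E|=|\ptl\bb|$, both inequalities are equalities. So $E_x$ is a ball of radius $\beta(r)$ for almost every $x$ with $r<r_0$, and
\[
\nu_1=\xi,\qquad|\nu_2|=s
\]
almost everywhere on $\ptl^*E$. By continuity these identities hold at every point of the regular part $\Sigma$ of $\ptl E$.

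Over $\{0<r<r_0\}$ we have $\nu_2\neq0$, so the slices $\Sigma_x$ are smooth hypersurfaces of $M_2$. For almost every $x_0$ in this set, $\Sigma_{x_0}$ is a non-empty open subset of the sphere $\ptl E_{x_0}$. Let $y_0$ be the center of that sphere. When $x$ moves away from $x_0$ along a curve, the slices move with outer normal velocity
\[
-\frac{\langle\nu_1,\dot x\rangle}{|\nu_2|}=-\frac cs\,\dot r=\beta'(r)\,\dot r,
\]
which is the same at all their points. So they are locally parallel to $\Sigma_{x_0}$, and lie on the spheres of center $y_0$ and radius $\beta(r)$. Hence $\Sigma$ contains an open piece of the translate $S$ of $\ptl\bb$ centered at $(o_1,y_0)$.

Let $Z$ be the singular set of $\ptl E$. By (B), $S\setminus Z$ is connected. Since $S$ and $\Sigma$ are analytic, the interior of $S\cap\Sigma$ in $S$ is closed in $S\setminus Z$. It follows that $S\setminus Z\subset\Sigma$. The area of $S$ already equals $|\ptl E|$, so $\ptl^*E=S$ up to a set of zero area, and $E$ is the ball bounded by $S$. This proves the claim. The same argument, with the field $s\,\nabla\rho$ on $M_2$ and the function $c$, proves it for $\sigma_1$.

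Assume now that equality holds in \eqref{eq:main}. By \eqref{eq:lower}, $E$ is an isoperimetric region, and so are $\sigma_2E$ and $\sigma_1\sigma_2E$. As in Lemma~\ref{lem:profile}, the last set is the ball of a profile curve. It gives equality in \eqref{eq:two}, so it is $\bb_H$. The claim, applied first to $\sigma_2E$ and then to $E$, shows that $E$ is congruent to $\bb_H$. The converse is obvious.
\end{proof}

Inequalities \eqref{eq:lower} and \eqref{eq:upper} also describe the profile. It is of class $C^1$ and strictly concave, $\log I$ is a convex function of $\log V$, and
\[
I(V)=\min_{H>H_0}\big\{|\ptl\bb_H|+H\,(V-|\bb_H|)\big\},
\]
in analogy with the last step of the proof in \cite{rit}.

\begin{corollary}
\label{cor:alex}
Let $M=H^m\times\rr^n$ or $M=H^m\times H^n$, with arbitrary negative curvatures on the hyperbolic factors. If $S\subset M$ is a compact connected embedded hypersurface without boundary and with constant mean curvature $H$, then $H>H_0$ and $S$ is congruent to $\ptl\bb_H$. In particular, $S$ bounds an isoperimetric region.
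\end{corollary}

\begin{proof}
Let $E$ be the bounded domain enclosed by $S$. As in \cite{hh}, we apply Alexandrov's reflection method with the hypersurfaces $\Pi\times M_2$, where $\Pi$ runs over the totally geodesic hyperplanes orthogonal to a geodesic of $M_1$. For each geodesic it gives a hyperplane of symmetry of $E$, and shows that $E$ meets every orbit of the translations along that geodesic in an interval or not at all.

All these hyperplanes contain the first component of the center of mass of $E$, which we may take as $o_1$. Using the geodesics through $o_1$, we see that the non-empty slices of $E$ in the first factor are balls centered at $o_1$. The same reasoning applies to the second factor. So $E$ is monotone, and the result follows from Lemma~\ref{lem:profile} and Theorem~\ref{th:main}.
\end{proof}

\end{document}
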